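# The critical window and the minimax rate for a sparse stochastic block model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-community stochastic block model with bounded average degree near the Kesten–Stigum threshold $\lambda=1$, and prove that the transition has width $n^{-1/3}$. The mean square overlap between the labels and a posterior sample has order $1/(n(1-\lambda))$ below this window, $n^{-2/3}$ inside it, and $(\lambda-1)^2$ above it. We deduce that the minimax rate for estimating the parameters on the region $\lambda\ge1$ is $n^{-1/3}$, with no logarithmic factor. The main tools are a representation of the score as the conditional expectation of a Skorohod integral, and a change of measure on the edges of one added vertex.

## 1. Introduction

Let $\sigma_1,\dots,\sigma_n$ be independent uniform signs. For a pair $e=\{u,v\}$ of distinct vertices put $s_e=\sigma_u\sigma_v$. Given $\sigma$, the graph $G$ contains each pair independently with probability
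$$\pi_e=\frac dn(1+\theta s_e).\tag{1.1}$$
Only $G$ is observed. We write $\widehat{\mathrm P}$ and $\widehat{\mathrm E}$ for the probability and expectation, and assume the following.

**(A1)** The parameter $(d,\theta)$ lies in a compact rectangle $\mathcal K$, contained in $(0,\infty)\times(0,1)$ or in $(0,\infty)\times(-1,0)$, whose interior meets the curve $d\theta^2=1$.

The parameter may depend on $n$. We set
$$\lambda=d\theta^2,\qquad\varepsilon=\lambda-1,\qquad w=n^{-1/3},\qquad\widehat Q_n=\frac1{n^2}\sum_{u,v}\widehat{\mathrm E}\Big[\widehat{\mathrm E}[\sigma_u\sigma_v\mid G]^2\Big].$$
Thus $1-\widehat Q_n$ is the least mean square error per entry for estimating $\sigma\sigma^{\top}$. We denote by $\widehat I_n$ the Fisher information of $G$ for $\theta$. For fixed parameters the following is known.

**Proposition 1.1** ([13, 14, 16]). *If $\lambda\le1$, then $\widehat Q_n\to0$. If $\lambda>1$, then $\liminf\widehat Q_n>0$. The parameter can be estimated consistently on $\{\lambda>1\}$, but not on $\{\lambda<1\}$.*

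We call the model subcritical, critical or supercritical when $\varepsilon\le-w$, $|\varepsilon|\le w$ or $\varepsilon\ge w$, respectively.

The threshold was predicted by Decelle et al. [8]. Mossel, Neeman and Sly [15] and Yu and Polyanskiy [19] found the optimal accuracy for fixed $\lambda>1$. Ghandali [10] discusses the threshold in terms of decision theory and Fisher information. At $\lambda=1$, the second moment method gives only $\widehat Q_n\le n^{-1/2+o(1)}$. Information percolation [1, 17] reaches the threshold in symmetric synchronization models, but stops strictly below it for (1.1).

Gaussian models suggest the true scale. The spiked eigenvalue transition has width $n^{-1/3}$ [3], and Talagrand [18] conjectured a mean square overlap of order $n^{-2/3}$ in the critical Sherrington–Kirkpatrick model. We recall that Du and Huang [9] have announced a proof of that conjecture, which is not used here. To our knowledge, the width of the window, the critical overlap and the minimax estimation rate were all unknown for the sparse block model. The objective of this paper is to determine them.

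Our starting point is the work of Ben Alaya, Kebaier, Pap and Tran [6] on a discretely observed jump-type CIR process. Following Gobet [11], they write an intractable score as the conditional expectation of a Skorohod integral, and they replace density estimates by a change of measure. Here the labels play the role of the unobserved path, and the Skorohod integral is taken with respect to the edges. The Skorohod isometry then bounds both the Fisher information and the posterior fluctuations of the overlap (Section 4).

The first difficulty is that approximation by a tree is too coarse at the scale $n^{-2/3}$. We use instead a cavity identity at finite $n$, obtained by a change of measure (Lemma 4.4). The second difficulty is that this identity appears to allow a vanishing overlap above the threshold. We exclude this at the edge of the window and propagate the exclusion by a martingale argument.

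Several auxiliary ideas are classical. They are the cavity method [18], the control of overlap fluctuations by a derivative in the signal strength [5], second moment bounds on the overlap [4], and the use of a quadratic differential inequality as in percolation [2].

Section 2 states the results and Section 3 proves them. Section 4 contains the score representation and the cavity identity, and Section 5 proves the overlap estimates. Appendix A contains the remaining proofs and Appendix B lists standard facts.

## 2. Main results

Positive constants $c,C$ depend only on $\mathcal K$ and may change from line to line. We write $a\asymp b$ for $cb\le a\le Cb$. All statements are for large $n$.

### 2.1. Overlap and information

#### 2.1.1. Subcritical case

**Theorem 2.1.** *Assume (A1) and $\varepsilon\le-n^{-1/3}$. Then $\widehat Q_n\asymp(n|\varepsilon|)^{-1}$ and $\widehat I_n\le C\varepsilon^{-2}$.*

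#### 2.1.2. Critical case

**Theorem 2.2.** *Assume (A1) and $|\varepsilon|\le n^{-1/3}$. Then $\widehat Q_n\asymp n^{-2/3}$ and $\widehat I_n\le Cn^{2/3}$.*

#### 2.1.3. Supercritical case

**Theorem 2.3.** *Assume (A1) and $\varepsilon\ge n^{-1/3}$. Then $\widehat Q_n\asymp\varepsilon^2$ and $\widehat I_n\le Cn\varepsilon$. If $\varepsilon\to0$ and $n\varepsilon^3\to\infty$, then $\widehat Q_n/\varepsilon^2\to1$.*

### 2.2. Estimation

Let $\Theta=\{(d,\theta)\in\mathcal K:d\theta^2\ge1\}$. The edge count estimates $d$ at rate $n^{-1/2}$, so the question concerns $\theta$.

**Theorem 2.4.** *Assume (A1). There are estimators $\hat\theta_n=\hat\theta_n(G)$ such that*
$$\lim_{y\to\infty}\limsup_{n\to\infty}\ \sup_\Theta\widehat{\mathrm P}\big(|\hat\theta_n-\theta|>yn^{-1/3}\big)=0.$$
*Conversely, every estimator $\tilde\theta_n$, even one that is given $d$, satisfies*
$$\sup_\Theta\widehat{\mathrm P}\big(|\tilde\theta_n-\theta|>cn^{-1/3}\big)\ge\tfrac14.$$

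**Remark 2.5.** Consider testing $\lambda=1$ against $\lambda\ge1+\varepsilon_n$ within $\mathcal K$. By Theorem 2.4, the sum of the two errors can be made to vanish if $n\varepsilon_n^3\to\infty$. By Theorem 2.2 and Lemma B.3, it is at least $1-o(1)$ for every test if $n\varepsilon_n^3\to0$.

**Remark 2.6.** By Cauchy–Schwarz, any labelling $\hat\sigma(G)$ satisfies $\widehat{\mathrm E}(n^{-1}\sum_u\hat\sigma_u\sigma_u)^2\le\widehat Q_n^{1/2}$. At the threshold, at most $n/2+O_P(n^{5/6})$ vertices can therefore be labelled correctly.

**Remark 2.7.** We prove only upper bounds for $\widehat I_n$, and we do not identify a limit law inside the window. The estimator is based on likelihoods and is not claimed to run in polynomial time.

## 3. Proof of main results

We work with a Poisson version of the model, with probability $\mathrm P$ and expectation $\mathrm E$. Given $\sigma$, the pairs carry independent Poisson processes $N_e(t)$ of rates $(1+\theta s_e)/n$. Let $G_t$ be the multigraph at time $t$, and let $G=G_d$. The likelihood ratio of the process up to time $t$, relative to $\theta=0$, is
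$$L_t=2^{-n}\sum_\sigma\prod_e(1+\theta s_e)^{N_e(t)}\exp(-t\theta s_e/n).\tag{3.1}$$
In particular, the posterior given the past depends only on $G_t$.

We write $\langle\cdot\rangle$ for the average over independent posterior samples $\sigma^1,\sigma^2,\dots$. Probabilities involving these samples refer to $\mathrm E\langle\cdot\rangle$. Put
$$m_{uv}=\langle\sigma_u\sigma_v\rangle,\qquad R_{ab}=\frac1n\sum_u\sigma_u^a\sigma_u^b,\qquad R=R_{12},$$
$$A=\langle R^2\rangle=\frac1{n^2}\sum_{u,v}m_{uv}^2,\qquad Q=\mathrm EA.$$
For fixed $\theta$, let $A(z)$ and $Q(z)$ be these quantities at time $t=(1+z)/\theta^2$, so that $Q=Q(\varepsilon)$. Each $m_{uv}$ is a martingale in time. Hence $A$ is a submartingale and the derivative $Q'$ in $z$ is nonnegative.

The estimates below are uniform on any set $\{0<d\le d^*,\ \theta_*\le|\theta|\le\theta^*\}$ with $0<\theta_*<\theta^*<1$. We fix a sufficiently large one, containing a neighbourhood of $\mathcal K$.

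**Lemma 3.1.** *Let $\mathcal S$ be the event that $G$ has no multiple edge. Then $\mathrm P(\mathcal S)\ge c$, every event $B$ satisfies $\widehat{\mathrm P}(B)\le C\,\mathrm P(B)+n^{-2}$, and*
$$\widehat Q_n=(1+o(1))\,\mathrm E[A\mid\mathcal S]+O(n^{-2}).$$

**Lemma 3.2.** *Let $I$ be the Fisher information for $\theta$ in the Poisson model.*

(i) *$I\le Cn(Q+Q')$.*

(ii) *$\partial_\theta\,\mathrm E\log L_d=\frac dn\sum_e\mathrm E[m_e\log(1+\theta m_e)]$.*

(iii) *$\operatorname{Var}(\log L_d)\le CnQ$.*

(iv) *With $\varphi(x)=(1+x)\log(1+x)-x$, we have*
$$\log L_t=\int_0^t\frac1n\sum_e\varphi(\theta m_e(t'))\,dt'+M_t,$$
*where $M$ is a martingale. On any time interval, the mean increment of the integral and the mean square increment of $M$ are at most $Cn\int Q$.*

Let $r_n=r_n(\varepsilon)$ equal $(n|\varepsilon|)^{-1/2}$, $w$ or $\varepsilon$ in the subcritical, critical or supercritical case. Define
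$$\Phi(z)=\sqrt{z/n}+z^3+\sqrt{Q'(z)/n}.$$

**Proposition 3.3.** *There is $\varepsilon_0>0$ such that the following hold.*

(i) *$Q\le Cr_n^2$.*

(ii) *If $\varepsilon\le0$, $\eta\in(0,1)$ and $n\ge n(\eta)$, then $\mathrm P(A<\eta^2r_n^2/8)\le C\eta$.*

(iii) *If $w\le\varepsilon\le\varepsilon_0$, then*
$$\mathrm E\big[|A-\varepsilon^2|\,;\,A\ge\varepsilon^2/128\big]+\mathrm E|m_{12}|^3\le C\Phi(\varepsilon).$$

(iv) *If $y\ge1$, $n\ge n(y)$ and $yw\le\varepsilon\le\varepsilon_0$, then*
$$\mathrm P\big(A(z)\ge z^2/128\ \text{ for all }z\in[yw,\varepsilon]\big)\ge1-C(y^{-3/2}+\varepsilon).$$

Lemma 3.2 (i)–(ii) is proved in Section 4 and Proposition 3.3 in Section 5. The other statements are proved in Appendix A.

### 3.1. Proof of Theorems 2.1, 2.2 and 2.3

Lemma 3.1 and Proposition 3.3 (i) give $\widehat Q_n\le Cr_n^2$.

Choose $\eta$, $1/y$ and $\varepsilon_1\le\varepsilon_0$ so small that the exceptional probabilities in (ii) and (iv) are below $\mathrm P(\mathcal S)/2$ for $\varepsilon\le\varepsilon_1$. Then $Q$ and $\widehat Q_n$ are at least $cr_n^2$ for $\varepsilon\le0$ and for $yw\le\varepsilon\le\varepsilon_1$. Both are nondecreasing in $d$, because a smaller $d$ is obtained by deleting edges at random. The lower bounds therefore hold for all $\varepsilon$.

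Suppose that $w\ll\varepsilon\ll1$, and fix $\eta\in(0,1/2)$. By (i), there are $z_-\in[(1-\eta)\varepsilon,\varepsilon]$ and $z_+\in[\varepsilon,(1+\eta)\varepsilon]$ with $Q'(z_\pm)\le C\varepsilon/\eta$. Parts (iii) and (iv) give $\mathrm E|A(z_\pm)-z_\pm^2|=o(\varepsilon^2)$. Since $A$ is a submartingale,
$$\mathrm E|A(\varepsilon)-z_+^2|\le2\mathrm E(A(z_+)-z_+^2)_++z_+^2-Q(z_-)\le(4\eta+o(1))\varepsilon^2.$$
Thus $A/\varepsilon^2\to1$ in $L^1$, and Lemma 3.1 gives $\widehat Q_n/\varepsilon^2\to1$.

By Lemma B.3, $I$ is also nondecreasing in $d$. We average Lemma 3.2 (i) over $[\varepsilon,\varepsilon+h]$, where $h=\max(|\varepsilon|,w)/2$. This gives
$$I\le CnQ(\varepsilon+h)/h\le\frac{Cnr_n^2}{\max(|\varepsilon|,w)}.\tag{3.2}$$

The model (1.1) is obtained by erasing multiplicities in the Poisson model with means $-\log(1-\pi_e)=\frac{d'}n(1+\theta's_e)$. Here $(d',\theta')-(d,\theta)$ and its $\theta$-derivative are $O(1/n)$. The information for $d'$ is $O(n)$, even if $\sigma$ is observed. So Lemma B.3 gives (3.2) for $\widehat I_n$. ∎

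### 3.2. Proof of Theorem 2.4

For the lower bound, take $(d,\theta)$ in the interior of $\mathcal K$ with $\lambda=1$, and increase $|\theta|$ by $3\eta w$. By Theorem 2.2 and Lemma B.3, the two laws are within total variation distance $C\eta$. For small $\eta$, any estimator errs by more than $\eta w$ with probability at least $1/4$ under one of them.

For the upper bound, Lemma 3.1 allows us to work in the Poisson model. We may also randomize, since taking a conditional median given $G$ at most doubles the error probability. Giving the edges independent uniform times in $[0,d]$ then produces the process $(G_t)_{t\le d}$. All $O_P$ terms below are uniform in the parameter.

**Step 1: a statistic.** Suppose first that $d$ is known. Define $\theta(\tau)$, with the sign prescribed by $\mathcal K$, by $d\,\theta(\tau)^2=1+\tau w$. Here $-1\le\tau\le\tau_n$, where $|\theta(\tau_n)|=\theta^*$. We allow any true value $\tau_0\in[-1,\tau_n-1]$.

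Let $L_t^\tau$ be (3.1) at $\theta(\tau)$, and let $L_t=L_t^{\tau_0}$. For $j\in\{1,2,4,\dots\}$ with $j\le n$, put
$$t_j=\frac d{1+jw},\qquad\Lambda_j(\tau)=\log\frac{L_d^\tau}{L_{t_j}^\tau}.$$
Let $\exp\bar\Lambda_j$ be the average of $\exp\Lambda_j(\tau)$ over $\tau\in[-1,j\wedge\tau_n]$, and set
$$V=\max_j(\bar\Lambda_j-j^2).$$
Let $i$ be the least power of two with $i\ge\tau_0+2$. We claim that
$$V=\Lambda_i(\tau_0)+O_P(i^2).\tag{3.3}$$

Both $\exp\bar\Lambda_j$ and $\exp\Lambda_j(\tau_0)$ are conditional likelihood ratios given the past at $t_j$. Hence $\mathrm E\exp(\bar\Lambda_j-\Lambda_j(\tau_0))=1$. A union bound gives
$$\max_j\big(\bar\Lambda_j-\Lambda_j(\tau_0)-j^2/2\big)\le O_P(1).$$

Next, $\Lambda_j(\tau_0)-\Lambda_i(\tau_0)=\log(L_{t_i}/L_{t_j})$. Its maximum over $j\le i$ is at most $O_P(1)$, because $(L_{t_i}/L_t)_{t\ge t_i}$ is a positive martingale of mean one. For $j>i$, its mean is at most $Cj$ by Lemma 3.2 (iv), since $Q\le Cw^2$ before time $t_i$. Its negative part has mean at most one. It therefore exceeds $y+j^2/2$ with probability at most $Cj/(y+j^2/2)$. The sum of these bounds over dyadic $j$ tends to zero as $y\to\infty$. This proves the upper bound in (3.3).

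For the lower bound, let $\tau\in[\tau_0,\tau_0+\eta i^{-1/2}]$ with $\eta\le1$. By (3.2) and Lemma B.3, $\mathrm E|L_t^\tau/L_t-1|\le C\eta$ for $t\le d$. So $\Lambda_i(\tau)\ge\Lambda_i(\tau_0)-2$ with probability at least $1-C\eta$. By Fubini's theorem and Markov's inequality, this holds on half of the interval with probability at least $1-C\eta$. In that case
$$\bar\Lambda_i\ge\Lambda_i(\tau_0)-2-\log(4i^{3/2}/\eta),$$
which proves (3.3).

**Step 2: the range $\tau_0\le Bn^{1/6}$, with $B$ fixed.** We apply Lemma 3.2 (iv) on $[t_i,d]$, using the variable $z=t\theta^2-1$. The martingale part is $O_P(i^{3/2})$. For fixed $y\ge1$, the drift over $\{z\le yw\}$ has mean at most $Cy^2i$.

Since $\varphi(x)=x^2/2+O(|x|^3)$, the remaining drift equals $\frac n4\int_{yw}^\varepsilon A(z)\,dz$ up to an error. By Proposition 3.3 (iii), the $L^1$ norm of this error is at most $Cn\int_{yw}^\varepsilon\Phi$. On the event in Proposition 3.3 (iv), replacing $A(z)$ by $z^2$ costs an error of the same size. These integrals are absent if $\varepsilon\le yw$. Otherwise, Cauchy–Schwarz and $Q\le C\varepsilon^2$ give
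$$n\int_{yw}^\varepsilon\Phi\le C\big(\sqrt{n\varepsilon^3}+n\varepsilon^4\big)\le C(1+B^2)i^2.$$
As $y$ is arbitrary, $V=\tau_0^3/12+O_P(i^2)$. Hence $\hat\tau_1=(12V)^{1/3}$ satisfies $\hat\tau_1-\tau_0=O_P(1)$.

**Step 3: the range $\tau_0\ge n^{1/6}/2$.** Let $K(\tau)$ be the mean of $\log L_d^\tau$ under $\tau$. Lemma 3.2 gives
$$\mathrm E|\log L_{t_i}|\le Cnw^2+2\le Ci^2,\qquad\operatorname{Var}(\log L_d)\le Cnw^2i^2\le Ci^4.$$
Thus $V=K(\tau_0)+O_P(\tau_0^2)$. By Lemma 3.2 (ii), the function $K$ is nondecreasing and
$$K'(\tau)\ge cnw\,(Q-1/n)\ge c\tau^2\qquad(\tau\ge1).$$
So a minimizer $\hat\tau_2$ of $|K(\cdot)-V|$ satisfies $\hat\tau_2-\tau_0=O_P(1)$.

Take $\hat\tau=\hat\tau_1$ if $\hat\tau_1\le n^{1/6}$, and $\hat\tau=\hat\tau_2$ otherwise. If $\tau_0\le n^{1/6}/2$, the first choice is made with probability tending to one. If $\tau_0\ge Bn^{1/6}$ with $B$ large, the second is, because $K(\tau_0)\ge c\tau_0^3$. In between, both choices are accurate. After projecting $\hat\tau$ onto $[-1,\tau_n]$, we obtain $\theta(\hat\tau)-\theta=O_P(w)$.

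**Step 4: unknown $d$.** We use Le Cam's discretization. Round the average degree to the grid $n^{-1/2}\mathbb Z$ and use it in place of $d$. With probability close to one, it equals one of a bounded number of deterministic points $d'=d+O(n^{-1/2})$. Each satisfies $d'\theta^2\ge1-w$, so Steps 1–3 apply under $(d',\theta)$. The likelihood ratio of $(d,\theta)$ to $(d',\theta)$ has second moment at most $\exp(Cn(d-d')^2)$. Cauchy–Schwarz and a union bound transfer the conclusion to $(d,\theta)$. ∎

## 4. Technical results

For a function $F$ of the multigraph, let $D_eF(G)=F(G+e)-F(G)$. Let $C_{ef}=\langle s_es_f\rangle-m_em_f$. Formula (3.1) gives
$$D_e\log L_d=\log(1+\theta m_e),\qquad D_fm_e=\frac{\theta C_{ef}}{1+\theta m_f}.\tag{4.1}$$
In the observed filtration, $N_f$ has intensity $(1+\theta m_f)/n$. The bounded martingale $m_e$ has finite variation, so $\mathrm Em_e^2$ is the mean sum of its squared jumps. It follows that
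$$Q'=\frac2{n^3}\sum_{e,f}\mathrm E\frac{C_{ef}^2}{1+\theta m_f}\ge\frac1{n^3}\sum_{e,f}\mathrm EC_{ef}^2.\tag{4.2}$$

Given $\sigma$, the Skorohod integral of a family $g=(g_e(G))$ is
$$\delta(g)=\sum_eN_e\,g_e(G-e)-\sum_e\pi_e\,g_e(G).$$

**Proposition 4.1.** *Let $\gamma$ be $C$-Lipschitz on $[-1,1]$ with $\gamma(0)=0$, and let $g_e=\gamma(m_e)$. Then*
$$\mathrm E\,\delta(g)^2\le Cn(Q+Q').\tag{4.3}$$
*For $\gamma(x)=x/(1+\theta x)$, we have*
$$\partial_\theta\log L_d=\mathrm E[\delta(g)\mid G].\tag{4.4}$$

*Proof.* Apply Lemma B.1 conditionally on $\sigma$. We have $\pi_e\le C/n$, $|g_e|\le C|m_e|$ and $|D_fg_e|\le C|C_{ef}|$. Together with (4.2), this gives (4.3).

Differentiating (3.1) gives
$$\partial_\theta\log L_d=\sum_eN_e\Big\langle\frac{s_e}{1+\theta s_e}\Big\rangle-\frac dn\sum_em_e.$$
When $N_e\ge1$, the bracket equals $\gamma(m_e(G-e))$. Also $\langle\pi_e\rangle\gamma(m_e)=dm_e/n$. This proves (4.4). ∎

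Lemma 3.2 (i) follows by Jensen's inequality. The derivative in Lemma 3.2 (ii) equals $\mathrm E[\delta(g)\log L_d]$ by (4.4). The duality formula of Lemma B.1 and (4.1) then give the stated expression.

Let $p$ be the positive semidefinite matrix $(m_{uv}/n)$, and put
$$S=\frac1n(\sigma^1)^{\top}p\,\sigma^2,\qquad T=\frac{Q+Q'}n,\qquad\Gamma=\frac1n+\mathrm E\langle R^4\rangle.$$
The variable $S$ is the average of $R_{13}R_{23}$ over $\sigma^3$. Hence $\langle|S|\rangle\le A$ and $\langle RS\rangle=\operatorname{Tr}p^3\ge0$.

**Lemma 4.2.** *If $\varepsilon\ge0$, then*
$$\mathrm E\langle(R^2-A)^2\rangle\le CT,\qquad\mathrm E\big\langle\big|S-R|R|\big|\big\rangle\le C\sqrt T.$$

*Proof.* For $g_e=m_e$,
$$\delta(g)-\mathrm E[\delta(g)\mid G]=-\frac{d\theta}n\sum_e(s_e-m_e)m_e.$$
So (4.3) gives $\mathrm E\sum_{e,f}m_em_fC_{ef}\le Cn^4T$. The first bound follows from this, (4.2), and the identity
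$$\langle(R^2-A)^2\rangle=\frac4{n^4}\sum_{e,f}\big(C_{ef}^2+2m_em_fC_{ef}\big).$$

The eigenvalues $p_k$ of $p$ lie in $[0,\sqrt A]$, and $\sum_kp_k^2=A$. Therefore
$$\langle(S-\sqrt AR)^2\rangle=\sum_kp_k^2(\sqrt A-p_k)^2\le A^2-\operatorname{Tr}p^4=\frac1{2n^4}\sum_{u,v,u',v'}(m_{uv}m_{u'v'}-m_{uu'}m_{vv'})^2.$$
The last difference equals $C_{uu',vv'}-C_{uv,u'v'}$, where a covariance involving a diagonal pair is zero. So the mean of the left side is at most $CT$. Finally, $\big|\sqrt AR-R|R|\big|\le|A-R^2|$. ∎

**Lemma 4.3.** *We have $\mathrm P(R^2>12\max(\varepsilon,w))\le n^{-3}$. If $\varepsilon\le-w$, then $\mathrm P(|R|>n^{-1/4})\le n^{-3}$.*

**Lemma 4.4.** *Let $\varepsilon\le\varepsilon_0$, with $\varepsilon_0$ small. Then $\mathrm Em_{12}^4\le C\Gamma$. For every Lipschitz $\phi:\mathbb R\to[-1,1]$,*
$$\big|\mathrm E\langle\phi(R)(\lambda^2S-\varepsilon R)\rangle-n^{-1}\mathcal D(\phi)\big|\le C\Gamma^{3/4},\tag{4.5}$$
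*where $|\mathcal D(\phi)|\le2\|\phi'\|_\infty$. If moreover $\phi'=1/x$ on $(-x,x)$ with $2/n\le x\le1$, and $\phi'\ge-\beta$ with $\beta\ge0$, then*
$$\mathcal D(\phi)\ge\frac{c_0}x\,\mathrm P(|R|\le x/2)-2\beta\tag{4.6}$$
*for a constant $c_0>0$.*

## 5. Proof of the overlap estimates

This section proves Proposition 3.3.

### 5.1. Proof of (iii)

Let $w\le\varepsilon\le\varepsilon_0$. Lemma 4.3 gives $Q\le13\varepsilon$, so $\sqrt T\le C\Phi$. Put
$$H(r)=|r|\,\big||r|-\varepsilon\big|,\qquad\mathcal E=\mathrm E\langle H(R)\rangle.$$
We have $r^2\le2H(r)$ for $|r|\ge2\varepsilon$. With Lemma 4.3, this yields
$$Q\le4\varepsilon^2+2\mathcal E,\qquad\Gamma\le2/n+16\varepsilon^4+24\varepsilon\mathcal E.\tag{5.1}$$

Let $x=(n\varepsilon)^{-1/2}\le\varepsilon$ and
$$\phi(r)=\tanh\Big(\frac rx\Big)\tanh\Big(\frac{r^2-\varepsilon^2}{\varepsilon x}\Big).$$
Then $\|\phi'\|_\infty\le C/x$. Since $H(r)\le\min(r^2+\varepsilon|r|,\,|r^2-\varepsilon^2|)$, we also have
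$$\phi(r)(r|r|-\varepsilon r)\ge H(r)-C\varepsilon x.$$
Note that $\varepsilon x=1/(nx)=\sqrt{\varepsilon/n}\ge n^{-3/4}$. Lemma 4.2, (4.5) and (5.1) give
$$\mathcal E\le C(\Phi+\varepsilon Q+\Gamma^{3/4})\le C\big(\Phi+\varepsilon\mathcal E+(\varepsilon^3)^{1/4}\mathcal E^{3/4}\big).$$
For small $\varepsilon_0$, Young's inequality yields
$$\mathcal E+\Gamma^{3/4}\le C\Phi.\tag{5.2}$$
In particular, $\mathrm E|m_{12}|^3\le C\Gamma^{3/4}\le C\Phi$.

Suppose that $A\ge\varepsilon^2/128$. If $R^2\ge\varepsilon^2/256$, then $|R^2-\varepsilon^2|\le17H(R)$. Otherwise $|A-R^2|\ge A/2$. In both cases
$$|A-\varepsilon^2|\le C\big(H(R)+|A-R^2|\big).$$
Now (5.2) and Lemma 4.2 prove (iii). ∎

### 5.2. Proof of (i) and (ii)

Let $w\le\varepsilon\le\varepsilon_0/2$. By (5.1) and (5.2),
$$Q(z)\le C_1\big(\varepsilon^2+\sqrt{Q'(z)/n}\big),\qquad z\in[\varepsilon,2\varepsilon].$$
If $Q(\varepsilon)>2C_1\varepsilon^2$, monotonicity gives $Q'\ge nQ^2/(4C_1^2)$ on this interval. Integrating $(1/Q)'$ then gives
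$$Q(\varepsilon)\le4C_1^2/(n\varepsilon)\le4C_1^2\varepsilon^2.$$
So $Q\le C\varepsilon^2$ in either case. This bound is trivial for $\varepsilon\ge\varepsilon_0/2$. Monotonicity gives $Q\le Cw^2$ for all $\varepsilon\le w$.

Now let $\varepsilon\le0$. Lemma 4.3 gives $\Gamma\le2/n+12wQ\le C/n$. Let $\phi_x(r)$ be $r/x$ truncated to $[-1,1]$.

If $\varepsilon\le-w$, take $x=n^{-1/4}$. Then $\phi_x(R)=R/x$ outside an event of probability $n^{-3}$. Since $\langle RS\rangle\ge0$, (4.5) gives $|\varepsilon|Q/x\le Cn^{-3/4}$. This completes the proof of (i).

For (ii), take $x=\eta r_n$. By (4.5) and (4.6),
$$\mathrm P(|R|\le x/2)\le Cnx\big(Q+|\varepsilon|\sqrt Q+n^{-3/4}\big)\le C\eta.$$
If $A<x^2/8$, the posterior probability of $\{|R|\le x/2\}$ is at least $1/2$. This proves (ii). ∎

### 5.3. Proof of (iv)

We may assume that $y$ is large. By (i), we can choose deterministic points $z_j\in[2^jw,2^{j+1}w]$ with $Q'(z_j)\le Cz_j$. At these points,
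$$T\le Cz_j/n,\qquad\Phi(z_j)/z_j^2\le C(2^{-3j/2}+z_j).\tag{5.3}$$
Let $j_0$ be the largest integer with $2^{j_0+1}\le y$.

**Step 1: the first scale.** We work at $z=z_{j_0}$. Put $b=z/16$ and $x=\sqrt{c_0/(nz)}\le b$. Let $\phi$ be odd and piecewise linear, with
$$\phi(0)=0,\qquad\phi(x)=\phi(2b)=1,\qquad\phi=0\ \text{ on }[3b,\infty).$$
Set $\psi(r)=r\phi(r)+x\mathbf 1_{\{|r|\le x/2\}}$. Then $\psi\ge0$, and $\psi(r)\ge\max(|r|/2,x/4)$ for $|r|\le2b$. By (4.5) and (4.6),
$$z\,\mathrm E\langle\psi(R)\rangle\le(1+z)^2\,\mathrm E\langle|\phi(R_{12})R_{13}R_{23}|\rangle+\frac{32}{nz}+C\Gamma^{3/4}.\tag{5.4}$$

Let $\Xi=|R_{13}^2-R_{12}^2|+|R_{23}^2-R_{12}^2|$. Then $|R_{13}R_{23}|\le R_{12}^2+\Xi$, and $\mathrm E\langle\Xi^2\rangle\le CT$ by Lemma 4.2. Moreover,
$$|\phi(R_{12})R_{13}R_{23}|\le\begin{cases}10\,\Xi^2/b^2&\text{if }\Xi>b^2,\\ 6b\,\psi(R_{12})&\text{if }\Xi\le b^2\text{ and }|R_{12}|\ge b,\\ 4b\,\psi(R_{13})&\text{if }\Xi\le b^2\text{ and }|R_{12}|<b.\end{cases}$$
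The last case uses $|R_{13}|,|R_{23}|\le2b$. Since $10b(1+z)^2\le3z/4$, the terms containing $\psi$ can be absorbed on the left of (5.4).

For fixed $y$, Lemma 4.3 and (i) give $\Gamma=O(1/n)$, so $\Gamma^{3/4}=o(1/(nz))$. Also $T/b^2\le C/(nz)$. Hence $\mathrm E\langle\psi(R)\rangle\le C/(nz^2)$, and
$$\mathrm P\big(A(z)<z^2/128\big)\le2\,\mathrm P(|R|\le z/8)\le\frac C{nz^2x}\le Cy^{-3/2}.\tag{5.5}$$

**Step 2: propagation.** Let $j\ge j_0$ with $z_j\le\varepsilon$. By (iii) and (5.3),
$$\mathrm P\big(z_j^2/128\le A(z_j)<z_j^2/2\big)\le C(2^{-3j/2}+z_j).\tag{5.6}$$
Define $X=n^{-2}\sum_{u,v}m_{uv}(z_j)\sigma_u\sigma_v$, using the true labels. For $z\ge z_j$, its conditional mean given the observations up to $z$ is
$$X_z=\frac1{n^2}\sum_{u,v}m_{uv}(z_j)m_{uv}(z)\le\sqrt{A(z_j)A(z)}.$$
This martingale starts at $A(z_j)$. Jensen's inequality and Lemma 4.2 give $\mathrm E(X-A(z_j))^2\le Cz_j/n$. By Doob's inequality,
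$$\mathrm P\Big(\inf_{z\ge z_j}X_z<A(z_j)-z_j^2/4\Big)\le C2^{-3j}.\tag{5.7}$$

Suppose that $A(z_j)\ge z_j^2/128$ and that the events in (5.6) and (5.7) do not occur. Then $A(z_j)\ge z_j^2/2$ and $X_z\ge A(z_j)/2$. Since $z_{j+1}\le4z_j$,
$$A(z)\ge A(z_j)/4\ge z_j^2/8\ge z^2/128,\qquad z\in[z_j,z_{j+1}].$$
We start the induction with (5.5) and sum (5.6) and (5.7) over $j$. This proves (iv). ∎

## 6. Appendix A: Proof of technical results

### 6.1. Proof of Lemma 3.1

Let $\mathcal T$ be the event that $|\sum_u\sigma_u|\le n^{2/3}$ and that the numbers of edges with $s_e=\pm1$ are within $n^{2/3}$ of $dn(1\pm\theta)/4$. By Chernoff bounds, $\mathcal T^c$ has probability $o(n^{-2})$ in both models. On $\mathcal S\cap\mathcal T$, uniformly,
$$\log\frac{\widehat{\mathrm P}(\sigma,G)}{\mathrm P(\sigma,G)}=\sum_{e\in G}\pi_e-\frac12\sum_e\pi_e^2+o(1)=\frac{d^2(1+\theta^2)}4+o(1).$$
This gives the first two assertions. It also shows that $\widehat{\mathrm P}=(1+o(1))\,\mathrm P(\cdot\mid\mathcal S)$ on $\mathcal T$.

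For a finite measure $\mu$ on pairs $(\sigma,G)$, consider
$$\sum_G\frac1{\mu(G)}\sum_{\sigma^1,\sigma^2}\mu(\sigma^1,G)\mu(\sigma^2,G)R_{12}^2.$$
This equals $\widehat Q_n$ for $\mu=\widehat{\mathrm P}$, and $\mathrm E[A\mid\mathcal S]$ for $\mu=\mathrm P(\cdot\mid\mathcal S)$. Its partial derivatives in the masses of $\mu$ lie in $[-1,2]$. Restricting either measure to $\mathcal T$ therefore changes it by $O(n^{-2})$. The two restricted values have ratio $1+o(1)$. ∎

### 6.2. Proof of Lemma 4.3

Let $\mathrm E_0$ denote expectation under $\theta=0$, and let $F=\langle\mathbf 1_{\{|R|>x\}}\rangle$. For $y>0$,
$$\mathrm EF=\mathrm E_0[L_dF]\le y+y^{-1}\mathrm E_0[L_d^2F].$$
Two of the products in (3.1), for labels with overlap $r$, have joint $\mathrm E_0$-moment $\exp(\lambda(nr^2-1)/2)$. Two independent uniform labellings have overlap $r$ with probability at most $\exp(-nr^2/2-nr^4/12)$. Optimizing in $y$ gives
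$$(\mathrm EF)^2\le4(n+1)\sup_{r>x}\exp\big(n\varepsilon r^2/2-nr^4/12\big).$$
The exponent is at most $-6n^{1/3}$ in the first case and $-n^{1/6}/2$ in the second. ∎

### 6.3. Proof of Lemma 4.4

**Step 1: change of measure.** Add a vertex $0$ with a uniform label, keeping the edge means (1.1). Write $\langle\cdot\rangle^+$ for the new posterior. Under a reference expectation $\mathrm E_\circ$, let this vertex have $\nu\sim\mathrm{Poisson}(d)$ edges, with independent uniform endpoints $v_1,\dots,v_\nu$. Given $\sigma$ and $\sigma_0=\omega$, their true law has density
$$\ell(\omega,\sigma)=\exp\Big(-\frac{d\theta\omega}n\sum_{u=1}^n\sigma_u\Big)\prod_{k\le\nu}(1+\theta\omega\sigma_{v_k}).$$
Let $\ell_{\rm e}$ and $\ell_{\rm o}$ be $\frac12(\ell(1,\cdot)\pm\ell(-1,\cdot))$. A superscript $a$ means evaluation at $\sigma^a$. Put $Z=\langle\ell_{\rm e}\rangle$ and $W=Z-1$. Given $G$, the new edges have density $Z$, and the posterior is reweighted by $\ell/Z$. Note that $Z^{-1}\le e^d(1-|\theta|)^{-\nu}$.

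For nonempty $J\subset\{1,\dots,6\}$, let $R_J=n^{-1}\sum_u\prod_{a\in J}\sigma_u^a$, and let $\rho=\sum_J|R_J|$. If $|J|\ge2$, then
$$\langle R_J^4\rangle=n^{-4}\sum_{u,v,u',v'}\langle\sigma_u\sigma_v\sigma_{u'}\sigma_{v'}\rangle^{|J|}\le\langle R^4\rangle.$$
If $|J|=1$, then $\mathrm E\langle R_J^4\rangle\le3n^{-2}$. Hence $\mathrm E\langle\rho^4\rangle\le C\Gamma$.

For $\kappa\ge1$ and $\omega_a\in\{-1,0,1\}$, the Poisson generating function gives
$$\mathrm E_\circ\Big[\kappa^\nu\prod_a\ell(\omega_a,\sigma^a)\Big]=\exp\big((\kappa-1)d+Y\big),\qquad Y=d\sum_J\theta^{|J|}\big(\kappa-\mathbf 1_{\{|J|=1\}}\big)R_J\prod_{a\in J}\omega_a.\tag{6.1}$$
Taking $\kappa=1$, expanding, and averaging over the signs, we get
$$\begin{aligned}\mathrm E_\circ[\ell_{\rm o}^1\ell_{\rm o}^2]&=\sinh\lambda R,&\mathrm E_\circ[\ell_{\rm o}^1\ell_{\rm o}^2\ell_{\rm e}^3]&=\lambda R+\lambda^2R_{13}R_{23}+O(\rho^3),\\ \mathrm E_\circ[\ell_{\rm e}^1\ell_{\rm e}^2]&=\cosh\lambda R,&\mathrm E_\circ[\ell_{\rm e}^1\ell_{\rm e}^2\ell_{\rm e}^3]&=1+O(\rho^2),\end{aligned}\tag{6.2}$$
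and
$$\mathrm E_\circ[\ell_{\rm o}^1\ell_{\rm o}^2\ell_{\rm o}^3\ell_{\rm o}^4]=d\theta^4R_{1234}+O(\rho^2).\tag{6.3}$$
The factor $\ell_{\rm e}^5-1$ corresponds to the operation $f\mapsto\frac12(f(1)+f(-1))-f(0)$ in $\omega_5$. This operation annihilates $1+Y$. So, for bounded $\kappa$,
$$\mathrm E_\circ\big[\kappa^\nu\ell_{\rm o}^1\ell_{\rm o}^2\ell_{\rm o}^3\ell_{\rm o}^4(\ell_{\rm e}^5-1)(\ell_{\rm e}^6-1)\big]=O(\rho^2).\tag{6.4}$$

**Step 2: fourth moments.** Let $Q_4=\mathrm E\langle R_{1234}^2\rangle=n^{-2}\sum_{u,v}\mathrm Em_{uv}^4$. Jensen's inequality and the exchangeability of the $n+1$ vertices give
$$Q_4\le\frac1n+\frac1n\sum_{v=1}^n\mathrm E\big(\langle\sigma_0\sigma_v\rangle^+\big)^4=\frac1n+\frac1n\sum_{v=1}^n\mathrm{EE}_\circ\frac{\langle\sigma_v\ell_{\rm o}\rangle^4}{Z^3}.$$
For $\eta>0$ and $\kappa=(1-|\theta|)^{-3}$, we have $Z^{-3}\le1+\eta+C_\eta\kappa^\nu W^2$. Also
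$$\frac1n\sum_v\langle\sigma_v\ell_{\rm o}\rangle^4=\langle R_{1234}\,\ell_{\rm o}^1\ell_{\rm o}^2\ell_{\rm o}^3\ell_{\rm o}^4\rangle.$$
By (6.3), (6.4) and Cauchy–Schwarz,
$$Q_4\le\frac1n+(1+\eta)d\theta^4Q_4+C_\eta\sqrt{Q_4\Gamma}.$$
Choose $\eta$ and $\varepsilon_0$ so that $(1+\eta)(1+\varepsilon_0)(\theta^*)^2<1$. Then $\mathrm Em_{12}^4\le Q_4\le C\Gamma$.

Expanding the product in $\ell$ shows that
$$W=\sum_{J}\theta^{|J|}\Big\langle\prod_{k\in J}\sigma_{v_k}\Big\rangle+O\big(2^\nu\langle|R_{\{1\}}|\rangle\big),$$
where $J$ now runs over the nonempty even subsets of $\{1,\dots,\nu\}$. Given $\nu$, each bracket in the sum has fourth moment $\mathrm E\langle R_{1234}^{|J|}\rangle\le Q_4$. Since $\nu$ has all exponential moments,
$$\mathrm{EE}_\circ[W^4Z^{-2}]\le C\Gamma.\tag{6.5}$$

**Step 3: the identity.** Let $\xi=\sigma_0^1\sigma_0^2$. The variable $R+\xi/n$ is symmetric in the $n+1$ vertices. Exchangeability therefore gives $\mathrm E\langle(\xi-R)\phi(R+\xi/n)\rangle^+=0$. Equivalently,
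$$\mathrm E\langle(\xi-R)\phi(R)\rangle^+=-\frac{\mathcal D(\phi)}n,\qquad\mathcal D(\phi):=\mathrm E\Big\langle(1-\xi R)\int_0^1\phi'(R+t\xi/n)\,dt\Big\rangle^+.$$
The left side equals $\mathrm{EE}_\circ[U/Z]$, where
$$U=\big\langle\phi(R)(\ell_{\rm o}^1\ell_{\rm o}^2-R\,\ell_{\rm e}^1\ell_{\rm e}^2)\big\rangle.$$
Write $1/Z=2-Z+W^2/Z$. By (6.2),
$$\mathrm{EE}_\circ[U(2-Z)]=\mathrm E\langle\phi(R)(\varepsilon R-\lambda^2S)\rangle+O(\Gamma^{3/4}).$$

For $\kappa=1$ and four samples, the sign average of $(\omega_1\omega_2-R_{12})(\omega_3\omega_4-R_{34})e^Y$ is $d\theta^4R_{1234}+O(\rho^2)$. Hence $\mathrm{EE}_\circ U^2\le C\sqrt\Gamma$. With (6.5), Cauchy–Schwarz gives
$$\mathrm{EE}_\circ\big[|U|W^2/Z\big]\le C\Gamma^{1/4}\Gamma^{1/2}.$$
This proves (4.5).

On $\{\nu=0\}$ we have $1\le\ell_{\rm e}\le e^d$. Therefore $\mathrm E\langle f(R)\rangle^+\ge e^{-2d}\,\mathrm E\langle f(R)\rangle$ for $f\ge0$. Both bounds on $\mathcal D(\phi)$ now follow from its definition. ∎

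### 6.4. Proof of Lemma 3.2 (iii) and (iv)

Generate the edge counts from the labels and independent uniform variables $U_{uv}$. Apply Lemma B.2 to the blocks $(\sigma_u,(U_{uv})_{v<u})$. The likelihood ratio $L^{(u)}$ of the graph without $u$ does not depend on block $u$.

The quotient $Z=L_d/L^{(u)}$ is the density of Section 6.3 for the remaining $n-1$ vertices, with reference mean $d/n$ on each new pair. Since $z\log^2z\le(z-1)^2$, the computation in (6.2) gives
$$\mathrm E\log^2Z\le\mathrm E\Big\langle\cosh\Big(\frac\lambda n\sum_{v\ne u}\sigma_v^1\sigma_v^2\Big)-1\Big\rangle_{G-u}\le CQ.$$
The last step uses Jensen's inequality to compare the posteriors given $G-u$ and $G$. This proves (iii).

By (3.1), the process $\log L_t$ jumps by $\log(1+\theta m_e)$ when $N_e$ jumps. Between jumps its derivative is $-\theta n^{-1}\sum_em_e$. Compensating the jumps gives the decomposition in (iv). The bounds follow from $\varphi(\theta m)+\log^2(1+\theta m)\le Cm^2$. ∎

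## 7. Appendix B: Useful results

**Lemma B.1** (Duality and isometry, see [12]). *Let $(N_e)$ be finitely many independent Poisson variables with means $\pi_e$. If $F$ and the $g_e$ have polynomial growth, then*
$$\mathrm E[F\delta(g)]=\sum_e\pi_e\mathrm E[g_eD_eF],\qquad\mathrm E\,\delta(g)^2=\sum_e\pi_e\mathrm Eg_e^2+\sum_{e,f}\pi_e\pi_f\mathrm E[D_fg_e\,D_eg_f].$$

**Lemma B.2** (Efron–Stein, [7, Theorem 3.1]). *Let $F$ be a square integrable function of independent variables $X_1,\dots,X_n$. If $F_u$ does not depend on $X_u$, then $\operatorname{Var}F\le\sum_u\mathrm E(F-F_u)^2$.*

**Lemma B.3.** *Let $(P_\theta)$ be a smooth family with Fisher information $I(\theta)$. A Markov kernel that does not depend on $\theta$ cannot increase $I$. Moreover, for $\theta<\theta'$,*
$$\|P_\theta-P_{\theta'}\|_{\rm TV}\le\frac12\int_\theta^{\theta'}\sqrt{I}.$$

These two facts follow from Jensen's inequality and Cauchy–Schwarz, respectively.

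## References

[1] E. Abbe, E. Boix-Adserà, An information-percolation bound for spin synchronization on general graphs, *Ann. Appl. Probab.* 30 (2020).

[2] M. Aizenman, C. Newman, Tree graph inequalities and critical behavior in percolation models, *J. Stat. Phys.* 36 (1984).

[3] J. Baik, G. Ben Arous, S. Péché, Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices, *Ann. Probab.* 33 (2005).

[4] J. Banks, C. Moore, R. Vershynin, N. Verzelen, J. Xu, Information-theoretic bounds and phase transitions in clustering, sparse PCA, and submatrix localization, *IEEE Trans. Inform. Theory* 64 (2018).

[5] J. Barbier, N. Macris, The adaptive interpolation method: a simple scheme to prove replica formulas in Bayesian inference, *Probab. Theory Related Fields* 174 (2019).

[6] M. Ben Alaya, A. Kebaier, G. Pap, N. K. Tran, Local asymptotic properties for the growth rate of a jump-type CIR process, arXiv preprint (2019).

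[7] S. Boucheron, G. Lugosi, P. Massart, *Concentration Inequalities*, Oxford University Press, 2013.

[8] A. Decelle, F. Krzakala, C. Moore, L. Zdeborová, Asymptotic analysis of the stochastic block model for modular networks and its algorithmic applications, *Phys. Rev. E* 84 (2011).

[9] H. Du, B. Huang, Fluctuations of the Sherrington–Kirkpatrick free energy at critical temperature, preprint (2026). Cited from memory.

[10] S. Ghandali, Slow beats fast at the Kesten–Stigum threshold, arXiv:2610.08872.

[11] E. Gobet, Local asymptotic mixed normality property for elliptic diffusion: a Malliavin calculus approach, *Bernoulli* 7 (2001).

[12] G. Last, Stochastic analysis for Poisson processes, in *Stochastic Analysis for Poisson Point Processes*, Springer, 2016.

[13] L. Massoulié, Community detection thresholds and the weak Ramanujan property, *Proc. STOC* (2014).

[14] E. Mossel, J. Neeman, A. Sly, Reconstruction and estimation in the planted partition model, *Probab. Theory Related Fields* 162 (2015).

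[15] E. Mossel, J. Neeman, A. Sly, Belief propagation, robust reconstruction and optimal recovery of block models, *Ann. Appl. Probab.* 26 (2016).

[16] E. Mossel, J. Neeman, A. Sly, A proof of the block model threshold conjecture, *Combinatorica* 38 (2018).

[17] Y. Polyanskiy, Y. Wu, Application of the information-percolation method to reconstruction problems on graphs, *Math. Stat. Learn.* 2 (2019).

[18] M. Talagrand, *Mean Field Models for Spin Glasses*, Volumes I and II, Springer, 2011.

[19] Q. Yu, Y. Polyanskiy, Ising model on locally tree-like graphs: uniqueness of solutions to cavity equations, arXiv:2211.15242.
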